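# The planar delta-Bose gas to constant order, and the moments and upper tail of the critical 2d Stochastic Heat Flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B_n$ be the binding energy of $n$ bosons in the plane with point interactions. We prove that $e^{-c_*n}B_n$ converges to a finite positive limit, where $e^{c_*}=8.567\ldots$ is the Hammer–Son constant. In particular $B_{n+1}/B_n\to e^{c_*}$. For the mass $X$ of the critical 2d Stochastic Heat Flow we deduce that $\log\mathbb E X^n\sim \mathrm{const}\cdot e^{c_*n}$ and that $\log\mathbb P(X>z)\sim-c_*^{-1}\log z\,\log\log z$.

## 1. Introduction

Lygkonis and Zygouras [LZ] bounded every fixed moment of the subcritical planar directed polymer. Their tool was a form of the inequality of Dell'Antonio, Figari and Teta [DFT] for point interactions, and they raised the question of the dependence on the order of the moment. We answer this question in the critical window.

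There the polymer converges to the Stochastic Heat Flow (SHF) $\mathcal Z_t(dx,dx')$ with parameter $\theta\in\mathbb R$ [CSZ, T]. Its $n$-th moment is the semigroup of the delta-Bose Hamiltonian $H_n$ [GQT], the renormalised version of $-\frac12\sum_i\Delta_i-g\sum_{i<j}\delta(x_i-x_j)$. Let $-B_n$ be the bottom of the spectrum of $H_n$ on symmetric functions. Then $B_2=e^\theta$.

Let $\kappa$ be the best constant in the Gagliardo–Nirenberg inequality $\|u\|_4^4\le\kappa\|\nabla u\|_2^2\|u\|_2^2$ on $\mathbb R^2$, and put
$$c_*=4\pi\kappa\approx2.148 .$$
Testing with a Gaussian gives $c_*\ge2$.

**Predictions.** Rajeev [R] predicted exponential growth of $B_n$. His mean-field formula, as stated in [LW], has a prefactor $\mathrm{const}/n$. Hammer and Son [HS] predicted $B_{n+1}/B_n\to8.567$. Numerics of Bazak and Petrov [BP] and a formal Bogoliubov calculation of Petrov [P] suggest that $\log(B_n/B_2)-c_*n$ converges, with limit $-1.91(1)$ according to [P].

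**Previous theorems.**

- The bound $B_n\le e^{Cn^2}$ follows from [DFT, DR, GQT].
- Ganguly and Nam [GN] proved that the $n$-th moment of the SHF is at least $\exp(e^{cn})$.
- Li and Wang [LW] proved $e^{cn}\le B_n\le e^{Cn\log n}$ and the corresponding upper bound on moments. For compactly supported test functions they obtained
$$e^{-(\log z)^{C\log\log\log z}}\le\mathbb P(X>z)\le e^{-c\log z\,\log\log z/\log\log\log z}.$$
- Frank and Seiringer [FS] have very recently confirmed the predicted exponential rate, $\log B_n\sim c_*n$.

To our knowledge, no earlier result determines $B_n$ even up to a constant factor. Our proofs do not use [FS], [GN] or [LW].

**Theorem 1.** *There is a universal constant $\beta_*\in\mathbb R$ such that*
$$\log(B_n/B_2)=c_*n+\beta_*+O(n^{-1/300}).$$
*In particular $B_{n+1}/B_n\to e^{c_*}$.*

This proves the ratio law of [HS] and the convergence predicted in [BP, P], and it rules out the prefactor $1/n$. We do not evaluate $\beta_*$, and the exponent $1/300$ is not optimised.

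Fix $t>0$ and a nonzero $\varphi\in C_c(\mathbb R^2)$ with $\varphi\ge0$. Let $X$ be either $\mathcal Z_t(\varphi,1)$ or $\mathcal Z_t(\varphi,\varphi)$.

**Theorem 2.** *As $n\to\infty$,*
$$\log\mathbb EX^n=tB_n+O(n^2)=(1+o(1))\,t\,e^{\theta+\beta_*}e^{c_*n}.$$

**Theorem 3.** *As $z\to\infty$,*
$$\log\mathbb P(X>z)=-\big(c_*^{-1}+o(1)\big)\log z\,\log\log z .$$

**Strategy.** We construct an almost optimal $n$-particle state in which all but $n^{1/10}$ particles occupy one Gagliardo–Nirenberg optimiser. In suitable variables, the energy of such a state does not depend on the particle number. The state can therefore be transplanted to any $N\in[n/2,2n]$. This shows that $\log B_n-c_*n$ is a Cauchy sequence, without diagonalising a Bogoliubov Hamiltonian.

## 2. Preliminaries

### 2.1 The Hamiltonian

Let $\mathfrak h=L^2(\mathbb R^2)$, $\mathfrak H_n=\mathrm{Sym}^n\mathfrak h$ and $\mathfrak X_n=\mathfrak h\otimes\mathfrak H_{n-2}$. The last $n-2$ particles of $\mathfrak X_n$ are called *spectators*. We use the unitary Fourier transform. Until Section 6, nonnegativity of vectors and kernels refers to momentum space, while products such as $u^2$ are taken in position space.

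The operator $T=-\frac12\Delta$ is multiplication by $e(k)=|k|^2/2$. Write $e_i=e(k_i)$, so that $H_0=\sum T_i$ is multiplication by $E=\sum e_i$. On $\mathfrak X_n$, whose first variable is $K$, put $E'=|K|^2/4+\sum_l e_l$.

For a cutoff $\Omega$ define
$$(\gamma\psi)(K)=\frac1{\sqrt\pi}\int_{|q|^2\le\Omega}\psi\big(\tfrac K2+q,\tfrac K2-q\big)\,dq,\qquad \Gamma=\binom n2^{1/2}\gamma\otimes1:\ \mathfrak H_n\to\mathfrak X_n .$$
For $\Omega=\infty$ we have $\gamma(u\otimes v)=\sqrt{4\pi}\,uv$.

For a pair $P=\{i,j\}$ put $q_P=(k_i-k_j)/2$ and
$$\xi_P=\binom n2^{-1/2}\xi\big(k_i+k_j,(k_l)_{l\notin P}\big)\,\mathbf 1(|q_P|^2\le\Omega).$$
Then $\Gamma^*\xi=\pi^{-1/2}\sum_P\xi_P$. For $\Omega<\infty$, integrating out $q_P$ in the diagonal terms gives
$$\Gamma(H_0+\lambda)^{-1}\Gamma^*=\log\Big(1+\frac\Omega{E'+\lambda}\Big)+\mathcal T^\Omega_\lambda,\qquad \langle\xi,\mathcal T_\lambda^\Omega\xi\rangle=\frac1\pi\sum_{P\ne P'}\int\frac{\overline{\xi_P}\,\xi_{P'}}{E+\lambda}\,dk. \tag{2.1}$$
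Uniformly in $\lambda>0$ and $\Omega\le\infty$,
$$\|\mathcal T^\Omega_\lambda\|\le Cn^2,\qquad \|(H_0+\lambda)^{-a}\Gamma^*\|\le n\lambda^{1/2-a}\quad(a=\tfrac34,\,1). \tag{2.2}$$
The first bound is the inequality of [DFT] (see also [GQT, Lemma 5.1]), summed over pairs. The second follows by integrating out $q$.

On $\mathfrak H_n$, the operator $H_n$ is given by the following quadratic form [DFT, DR]. It is the limit of the Hamiltonians with mollified potentials [GQT, GH]. Take $\Omega=\infty$ and any $\lambda>0$. The form domain consists of the vectors $\Psi=\phi+(H_0+\lambda)^{-1}\Gamma^*\xi$ with $\phi\in H^1$ and $\langle\xi,\log(1+E')\xi\rangle<\infty$, and
$$\langle\Psi,(H_n+\lambda)\Psi\rangle=\langle\phi,(H_0+\lambda)\phi\rangle+\big\langle\xi,\big(\log(E'+\lambda)-\theta-\mathcal T^\infty_\lambda\big)\xi\big\rangle. \tag{2.3}$$

Put $\ell_n=\sup\operatorname{spec}\big(\mathcal T_1^\infty-\log(1+E')\big)$. By dilation, the last operator in (2.3) has spectral infimum $\log\lambda-\theta-\ell_n$. Hence $B_n=e^{\theta+\ell_n}$.

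**Lemma 2.1.** *For fixed $n$, the number $\ell_n^\Omega:=\|\Gamma(H_0+1)^{-1}\Gamma^*\|-\log\Omega$ tends to $\ell_n$ as $\Omega\to\infty$.*

*Proof.* By (2.1), $\ell_n^\Omega=\sup\operatorname{spec}(\mathcal T_1^\Omega-J_\Omega)$, where $J_\Omega=-\log\big(\Omega^{-1}+(1+E')^{-1}\big)$. It suffices to test on $\xi\ge0$. Monotone convergence gives $\liminf\ell_n^\Omega\ge\ell_n$.

Also $\ell_n^\Omega\le\sup\operatorname{spec}(\mathcal T_1^\infty-J_\Omega)$. The right side tends to $\ell_n$, because $\mathcal T_1^\infty$ is bounded, $J_\Omega$ is uniformly bounded below, and $J_\Omega\to\log(1+E')$ in norm resolvent sense. ∎

**Conventions for Sections 2–5.** We take $n$ large, and then $\Omega<\infty$ large depending on $n$. Constants depend on neither. We set
$$A=n^{1/300},\qquad \Lambda=A^{1/6},\qquad L=n^{20}.$$

### 2.2 A two-component form

Following the auxiliary-particle formulation of [R, DR], define for $z=(\psi,\xi)\in\mathfrak H_N\oplus\mathfrak X_N$
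$$\mathcal F_N^\ell(z)=\langle\psi,(H_0+1)\psi\rangle-2\operatorname{Re}\langle\xi,\Gamma\psi\rangle+(\log\Omega+\ell)\|\xi\|^2 .$$
Minimising over $\psi$ gives
$$\mathcal F_N^\ell(z)\ge(\ell-\ell_N^\Omega)\|\xi\|^2. \tag{2.4}$$
Write $\mathcal F$ for the nonnegative form $\mathcal F_n^{\ell_n^\Omega}$, and also for its self-adjoint operator.

The same minimisation and a dilation give
$$\mathcal F(z)+(\lambda-1)\|\psi\|^2\ge\big(\log\lambda+\ell_n^\Omega-\ell_n^{\Omega/\lambda}\big)\|\xi\|^2 .$$
Taking $\lambda=3$ and $\lambda=\frac12$ and using Lemma 2.1, we get
$$\|\xi\|^2\le2\|\psi\|^2+\mathcal F(z),\qquad \|\psi\|^2\le2\|\xi\|^2+2\mathcal F(z). \tag{2.5}$$

The bounded operator $\Gamma(H_0+1)^{-1}\Gamma^*$ preserves nonnegativity, so it has nonnegative approximate top eigenvectors. We may therefore fix $z^\circ=(\psi^\circ,\xi^\circ)\ge0$ with
$$\|\xi^\circ\|=1,\qquad (H_0+1)\psi^\circ=\Gamma^*\xi^\circ,\qquad \|\mathcal Fz^\circ\|\le e^{-n}. \tag{2.6}$$
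The first component of $\mathcal Fz^\circ$ vanishes, and $\|\psi^\circ\|\asymp1$ by (2.5).

A subscript $y\in\mathbb R^2$ denotes spatial translation by $y$. Translations commute with $\mathcal F$.

### 2.3 Solitons

Let
$$\mathcal E(u)=\tfrac12\|\nabla u\|^2-\tfrac1{2\kappa}\|u\|_4^4 .$$
This is nonnegative when $\|u\|\le1$. A *soliton* is a unit vector with $\mathcal E(u)=0$. The solitons are the translates, dilates and phase multiples of one positive Schwartz function, and $Tu-\kappa^{-1}|u|^2u$ is a multiple of $u$ [W1, K].

We use the known quantitative stability of the Gagliardo–Nirenberg inequality [W2, CFL]. For each unit $v\in H^1$ there is a soliton $u$ with $\|\nabla u\|=\|\nabla v\|$ and
$$\|\nabla v\|^2\|v-u\|^2+\|\nabla(v-u)\|^2\le C\,\mathcal E(v). \tag{2.7}$$
For complex $v$, this follows from the real case applied to $|v|$ and the spectral gap of $T-\kappa^{-1}|u|^2$ above its ground state $u$.

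## 3. Expansion around a condensate

In this section $N\in[n/2,2n]$, and $u$ is a unit vector of one of two kinds:

- $\hat u$ is supported in $\{e\le A\}$; or
- $u$ is a soliton with $\|\nabla u\|\asymp1$.

Put
$$\mu=\langle u,Tu\rangle,\qquad M=\gamma(u\otimes\cdot),\qquad \sigma=\frac{Mu}{\sqrt2\,c_*}.$$
In both cases $\|Tu\|$, $\|M\|^2$ and $\|\sigma\|^2$ are at most $CA$.

Let $p_u^\perp$ be the projection onto $u^\perp$, and let $r=p_u^\perp(Tu-\kappa^{-1}|u|^2u)$. Then
$$\|r\|^2\le CA\,\mathcal E(u). \tag{3.1}$$
Indeed, $r=0$ for a soliton. For the first kind, $\hat r$ is supported in $\{e\le9A\}$. Along the great circle from $u$ in direction $r$, the function $\mathcal E$ is nonnegative, has initial derivative $2\|r\|$, and has second derivative at most $CA$. This gives (3.1).

Let $\mathcal N=\mathcal N^u$ count the particles outside $u$. On $\mathfrak X_N$ it counts only spectators. As in [LNSS], we identify $\mathfrak H_N$ with $\bigoplus_{j\le N}\mathrm{Sym}^j(u^\perp)$, and we do the same for the spectators. Let $a$ denote the annihilation operator on the Fock space of $u^\perp$. Then
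$$\begin{aligned}H_0&=\mathcal K+(N-\mathcal N)\mu+\big(\sqrt{N-\mathcal N}\,a(Tu)+\text{h.c.}\big),\\ \Gamma\psi&=\Gamma_+\psi+\sqrt{2(N-1-\mathcal N)}\,\mathsf M\psi+c_*\sqrt{(N-\mathcal N)(N-1-\mathcal N)}\;\sigma\otimes\psi.\end{aligned}\tag{3.2}$$
Here:

- $\mathcal K$ is the second quantisation of $p_u^\perp Tp_u^\perp$;
- $(\mathsf M\psi)_j=\sqrt{j+1}\,(M\otimes1)\psi_{j+1}$;
- $\Gamma_+$ acts on $\mathrm{Sym}^j(u^\perp)$ as the $j$-particle operator $\Gamma$.

The terms of $\mathcal F_N^\ell$ that are singular as $\Omega\to\infty$ do not involve $N$. They are
$$\mathcal F_+(z)=\langle\psi,(\mathcal K+1)\psi\rangle-2\operatorname{Re}\langle\xi,\Gamma_+\psi\rangle+\log\Omega\,\|\xi\|^2 .$$

Let $G=(\mathcal K+L)^{-1}$. We use the coordinates $\zeta=(\phi,\xi)$ defined by
$$\psi=\phi+G\Gamma_+^*\xi,$$
and we regard all forms also as functions of $\zeta$. Completing the square gives
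$$\mathcal F_+=\langle\phi,(\mathcal K+1)\phi\rangle-2\operatorname{Re}\langle\xi,R\phi\rangle+\langle\xi,S\xi\rangle, \tag{3.3}$$
where
$$R=(L-1)\Gamma_+G,\qquad S=\log\Omega-\Gamma_+G\Gamma_+^*-(L-1)\Gamma_+G^2\Gamma_+^* .$$
The operator $S$ commutes with $\mathcal N$, and $R$ lowers $\mathcal N$ by two.

**Lemma 3.1.** *As a map into the sector $\mathcal N=j\le2n$, the operator $G\Gamma_+^*$ has norm at most $2jL^{-1/2}$. On $\{\mathcal N\le m\}$, for $1\le m\le n^{1/10}$,*
$$S\ge-Cm^2,\qquad \|S\xi\|\le Cm^2\|\xi\|+\|\log(E'+L)\xi\|,$$
$$\|R\phi\|\le\sqrt{mA}\,\|(\mathcal K+1)^{1/2}\phi\|+CmA\|\phi\|.$$

*Proof.* In this proof $H_0$ and $\Gamma$ are the $j$-particle operators, and $G_0=(H_0+L)^{-1}$. We have
$$G\Gamma_+^*=G_0\Gamma^*+G_0Y,\qquad Y=(\Gamma_+^*-\Gamma^*)+(H_0-\mathcal K)G\Gamma_+^* .$$
On the excitation spaces, $\|H_0-\mathcal K\|\le CjA$ and $\|\Gamma_+^*-\Gamma^*\|\le Cj\|M\|$. With (2.2), this gives the first claim and $\|Y\|\le CjA$.

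By (2.1) and (2.2), $S$ then differs by $O(j^2)$ in norm from multiplication by $-\log\big(\Omega^{-1}+(E'+L)^{-1}\big)$. This function lies between $0$ and $\log(E'+L)$, which proves the bounds on $S$.

Finally, $\|R\phi\|\le L\|\Gamma G_0\phi\|+\|Y\|\|\phi\|$. Cauchy–Schwarz in $q$ gives
$$L^2\|\Gamma G_0\phi\|^2\le\frac1\pi\int\frac{L^2\,dq}{(|q|^2+L)^2(|q|^2+1/j)}\;\sum_P\big\langle\phi,(|q_P|^2+1/j)\phi\big\rangle\le Cj\log n\,\langle\phi,(\mathcal K+1)\phi\rangle .$$
Since $C\log n\le A$, the bound on $R$ follows. ∎

Define the following form, which does not depend on $N$:
$$\begin{aligned}\mathcal B(\phi,\xi,\eta)={}&\langle\phi,(\mathcal K+1-\mu\mathcal N)\phi\rangle+\operatorname{Re}\big\langle\xi,\;c_*(2\mathcal N+1)\sigma\otimes\phi-2R\phi\big\rangle+\langle\xi,S\xi\rangle\\&+c_*\|\eta\|^2-2\sqrt2\operatorname{Re}\langle\eta,\mathsf M\phi\rangle .\end{aligned}$$

**Lemma 3.2.** *In the coordinates $\zeta$, the form $\mathcal F_N^\ell$ couples only sectors whose values of $\mathcal N$ differ by at most $3$. Suppose $\zeta$ is supported in $\{\mathcal N\le n^{1/10}\}$, and define $\eta$ by*
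$$\xi=\sigma\otimes\phi+N^{-1/2}\eta .$$
*Then, for every $\beta\in\mathbb R$,*
$$\begin{aligned}\mathcal F_N^{c_*N+\beta}(\zeta)={}&N\mathcal E(u)\|\phi\|^2+2\sqrt N\operatorname{Re}\langle\phi,a(r)\phi\rangle+\mathcal B(\phi,\xi,\eta)+\beta\|\xi\|^2\\&+O(n^{-1/3})\big(\|\phi\|^2+\|\xi\|^2\big).\end{aligned}\tag{3.4}$$

*Proof.* The first statement is read off from (3.2) and (3.3).

The form $\mathcal F_N^\ell-\mathcal F_+-\ell\|\xi\|^2$ has norm at most $CnA$. By Lemma 3.1 we may replace $\psi$ by $\phi$ in it, with error $O(n^{-7})$. Next replace the three square roots in (3.2) by $\sqrt N$, $\sqrt{2N}$ and $N-\mathcal N-\frac12$. The error is $O(An^{3/20-1/2})=O(n^{-1/3})$. Now use
$$N\|\xi\|^2-2N\operatorname{Re}\langle\xi,\sigma\otimes\phi\rangle=\|\eta\|^2-N\|\sigma\|^2\|\phi\|^2,$$
$$\sqrt N\langle\xi,\mathsf M\phi\rangle=\sqrt N\langle\phi,a(M^*\sigma)\phi\rangle+\langle\eta,\mathsf M\phi\rangle .$$

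This gives (3.4) with $\mu-c_*\|\sigma\|^2$ in place of $\mathcal E(u)$, and $p_u^\perp(Tu-\sqrt2M^*\sigma)$ in place of $r$. For $u$ of the first kind these quantities equal $\mathcal E(u)$ and $r$. For solitons the differences tend to zero uniformly as $\Omega\to\infty$, so they are absorbed in the error. ∎

Put $\beta_N^\Omega=\ell_N^\Omega-c_*N$. Apply (3.4) with a fixed soliton, $\phi$ equal to the vacuum, and $\eta=0$, $\beta=0$. The right side is at most $C\log n$, and $\|\xi\|\asymp1$. So (2.4) gives
$$\beta_n^\Omega\ge-C\log n. \tag{3.5}$$

**Lemma 3.3.** *Let $N=n$ and $A\le m\le n^{1/10}$. For $\zeta$ supported in $\{\mathcal N\le m\}$, with sector components $\zeta_i$, put*
$$\mathcal D(\zeta)=\langle\phi,(\mathcal K+1)\phi\rangle+\|\eta\|^2+\big(n\mathcal E(u)+A^2m^2\big)\|\phi\|^2 .$$
*This form is diagonal in $\mathcal N$, and*
$$\sum_{i\ne j}|\mathcal F(\zeta_i,\zeta_j)|\le Cm^{-1/2}\mathcal D(\zeta), \tag{3.6}$$
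$$\mathcal F(\zeta)\ge\tfrac12\mathcal D(\zeta)-A^2m^2\|\phi\|^2+(\beta_n^\Omega)_+\|\xi\|^2. \tag{3.7}$$

*Proof.* Normalise $\mathcal D(\zeta)=1$. By Lemma 3.1 and (3.1),
$$\|\phi\|\le\frac1{Am},\qquad \|\xi\|\le\frac C{\sqrt A\,m},\qquad \|\eta\|\le1,$$
$$\|R\phi\|\le C\sqrt{mA},\qquad \|\mathsf M\phi\|\le\frac C{\sqrt{mA}},\qquad \sqrt n\,\|a(r)\phi\|\le C\sqrt{mA}.$$
The off-diagonal terms of (3.4) are those containing $a(r)$, $R$ or $\mathsf M$, together with the error term. Cauchy–Schwarz over the sectors gives (3.6).

Since $c_*\ge1$ and $S\ge-Cm^2$, the remaining terms add up to at least
$$1-A^2m^2\|\phi\|^2-C/A+\beta_n^\Omega\|\xi\|^2 .$$
Together with (3.5), this gives (3.7). ∎

## 4. Overlap with a condensate

**Proposition 4.1.** *There is a unit vector $v$, with $\hat v$ supported in $\{e\le A\}$ and $\|\hat v\|_\infty\le n^2$, such that*
$$\int_{\mathbb R^2}\big\|\mathbf 1(\mathcal N^v\le A)\,\psi_y^\circ\big\|^2dy\ge e^{-A}.$$

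We need two lemmas. The first is a mean-field lower bound whose error does not grow with $n$.

**Lemma 4.2.** *Let $h$ and $W$ be bounded self-adjoint operators on $\mathfrak h$ and $\mathfrak h\otimes\mathfrak h$, with $W$ symmetric under exchange. Suppose that for every unit $u$, the vector $W(u\otimes u)$, viewed as an integral kernel, has trace norm at most $b$. Then on $\mathfrak H_n$,*
$$\sum_ih_i+\frac1{n-1}\sum_{i<j}W_{ij}\ \ge\ n\inf_{\|u\|=1}\Big(\langle u,hu\rangle+\tfrac12\langle u^{\otimes2},Wu^{\otimes2}\rangle\Big)-b .$$

*Proof.* By density we may compress to a finite-dimensional one-particle space. This does not increase trace norms. Let $\Psi$ be an eigenvector for the lowest eigenvalue $E_0$. Choose a unit $u$ maximising $|\langle\Psi,u^{\otimes n}\rangle|$, and rescale $\Psi$ so that $\langle\Psi,u^{\otimes n}\rangle=1$.

For a unit $v\perp u$ and $\epsilon\in\mathbb C$ we have $|\langle\Psi,(u+\epsilon v)^{\otimes n}\rangle|\le(1+|\epsilon|^2)^{n/2}$. Expanding to second order in $\epsilon$ gives
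$$\langle\Psi,v\otimes u^{\otimes(n-1)}\rangle=0,\qquad |\langle\Psi,v\otimes v\otimes u^{\otimes(n-2)}\rangle|\le\frac1{n-1}.$$
By polarisation the last bound also holds for $v\otimes v'$, where $v,v'\perp u$ are unit vectors.

Pairing the eigenvalue equation with $u^{\otimes n}$ now gives
$$E_0=n\langle u,hu\rangle+\frac n2\langle u^{\otimes2},Wu^{\otimes2}\rangle+\frac n2\Big\langle\Psi,\big((p_u^\perp)^{\otimes2}Wu^{\otimes2}\big)\otimes u^{\otimes(n-2)}\Big\rangle .$$
By the singular value decomposition, the last term has modulus at most $b$. ∎

Define the Fourier multipliers
$$\chi=\mathbf 1(e\le\Lambda),\qquad h=\min(e,\Lambda/4),\qquad \nu=\min(e,1),$$
and write $u_{\rm f}=(1-\chi)u$. Fix a smooth radial $U_0:\mathbb R^2\to[0,1]$ that equals $0$ for $|x|\le1$ and $1$ for $|x|\ge2$. Put $U(x)=U_0(x/\Lambda)$.

**Lemma 4.3.** *For every sufficiently small $\delta>0$ there is $c_0>0$ such that, for large $n$ and all unit $u$,*
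$$\langle u,hu\rangle-\frac{\|u^2-u_{\rm f}^2\|^2}{2\kappa}+\Lambda^2\big(\langle u,\nu u\rangle-\delta\big)^2\ge c_0\iint U(x-x')|u(x)|^2|u(x')|^2\,dx\,dx'-\frac1n .$$

*Proof.* Call the left side $I$. The double integral is at most $1$, so we are done in any case where $I$ is bounded below by a positive constant. Since $\|u^2-u_{\rm f}^2\|^2\le C\Lambda$, we may assume $\delta/2\le\langle u,\nu u\rangle\le2\delta$.

Then $u$ has mass at most $2\delta$ in $\{e>1\}$. Hence any restriction of $u$ to a set of frequencies in $\{e\le\Lambda\}$ has squared supremum norm at most $C(1+\delta\Lambda)\le C\delta\Lambda$.

Write $u=u_0+u_1$ with $u_0=\mathbf 1(e\le\Lambda/4)u$. From
$$u^2-u_{\rm f}^2=u_0^2+2u_0u_1+(u_1-u_{\rm f})(u_1+u_{\rm f})$$
we get
$$\|u^2-u_{\rm f}^2\|^2\le\|u_0\|_4^4+4\big|\langle|u_0|^2u_0,u_1\rangle\big|+C\delta\Lambda\|u_1\|^2 .$$
For small $\delta$ it follows that
$$I\ge\mathcal E(u_0)+\frac\Lambda8\|u_1\|^2-\frac C\Lambda\big\|\mathbf 1(e>\Lambda/4)\,(|u_0|^2u_0)\big\|^2. \tag{4.1}$$
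Put $\alpha=\|\nabla u_0\|^2$. The subtracted term is at most $C\Lambda^{-1}\|u_0\|_\infty^2\|u_0\|_4^4\le C\delta\alpha$. So far the constants do not depend on $\delta$.

Apply (2.7) to $u_0/\|u_0\|$, and multiply the resulting soliton by $\|u_0\|$. This gives a function $Q$ with
$$\|\nabla Q\|^2=\alpha,\qquad \alpha\|u_0-Q\|^2+\|\nabla(u_0-Q)\|^2\le C\mathcal E(u_0).$$
Let $\alpha_0$ be a large absolute constant.

*Case 1: $\alpha\ge\alpha_0$.* Then $Q$ has little mass in $\{e\le1\}$, so $\|u_0-Q\|\ge\frac12$ and $\mathcal E(u_0)\ge c\alpha$. Thus $I\ge c\alpha_0/2$ for small $\delta$.

*Case 2: $\alpha<\alpha_0$ and $\|u_1\|^2\ge\delta/4$.* Then (4.1) gives $I\ge1$.

*Case 3: otherwise.* Since $\langle u,\nu u\rangle\le\alpha/2+\|u_1\|^2$, we have $\alpha\in[\delta/2,\alpha_0]$. Up to translation, $Q$ then lies in a bounded subset of Schwartz space. By Sobolev's inequality, the last norm in (4.1) is at most $C\|u_0-Q\|_{H^1}+n^{-2}$. Hence
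$$I\ge c(\delta)\|u-Q\|^2-n^{-2}.$$
The double integral is at most twice the mass of $u$ at distance more than $\Lambda/2$ from the centre of $Q$. It is therefore at most $4\|u-Q\|^2+n^{-2}$. ∎

### Proof of Proposition 4.1

Fix a small absolute constant $\delta>0$.

**Step 1: choosing a scale.** Let $\mathcal M_s=\sum_i\min(e_i/s,1)$. It decreases in $s$ and is $n$-Lipschitz in $\log s$.

By (2.2), $\|H_0^{1/4}\psi^\circ\|\le n$. So the set where $\mathcal M_{n^5}>\delta n$ has $|\psi^\circ|^2$-mass $O(1/n)$. At every other point, either $\mathcal M_s=\delta n$ for some $s\in[n^{-2},n^5]$, or $\mathcal M_{n^{-2}}<\delta n$.

Pigeonholing among $O(n\log n)$ possibilities, we find $s\in[n^{-2},n^5]$ and $\tau\le\delta n$ such that
$$\|\mathbf 1(|\mathcal M_s-\tau|\le1)\psi^\circ\|^2\ge n^{-2},\qquad\text{and}\quad\tau=\delta n\ \text{ unless } s=n^{-2}.$$
Write $\mathcal M=\mathcal M_s$. On $\mathfrak X_n$, define $\mathcal M$ as $2$ plus the same sum over the spectators. Put
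$$\|z\|_s^2=s\|\psi\|^2+\|\xi\|^2,\qquad w=\Lambda\sqrt n .$$

For $j\ge1$, the numbers $p(j)=\|\mathbf 1(|\mathcal M-\tau|\le jw)z^\circ\|_s^2$ lie between $n^{-4}$ and $Cn^5$. Hence $p(j+2)\le2p(j)$ for some integer $1\le j\le C\log n$. Let $f(x)$ equal $1$ for $|x-\tau|\le jw$, equal $0$ for $|x-\tau|\ge(j+1)w$, and be linear in between. Set
$$z=(\psi,\xi)=f(\mathcal M)z^\circ\ge0 .$$

Let $\mathcal M_P$ denote the value of $\mathcal M$ at the argument of $\xi_P$. The IMS localisation identity reads
$$\mathcal F(z)=\langle f^2z^\circ,\mathcal Fz^\circ\rangle+\frac1{\sqrt\pi}\sum_P\int\big(f(\mathcal M)-f(\mathcal M_P)\big)^2\,\xi_P^\circ\,\psi^\circ\,dk .$$
We have $0\le\mathcal M_P-\mathcal M\le2$. This difference vanishes unless one particle of $P$ has energy at most $s$, which confines $q_P$ to a set of area at most $4\pi s$. By Cauchy–Schwarz the sum is at most $Cnw^{-2}p(j+2)$. With (2.6),
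$$\mathcal F(z)\le C\Lambda^{-2}\|z\|_s^2. \tag{4.2}$$
On the support of $z$ we have $|\mathcal M-\tau|\le C\Lambda\sqrt n\log n$, and hence $\mathcal M\le2\delta n$.

Until the end of Step 4, we measure energies in units of $s$ and multiply $\psi$ by $\sqrt s$. Then $\|\cdot\|_s$ becomes the usual norm, $\mathcal M=\sum\nu_i$, and the cutoff becomes $\Omega'=\Omega/s$. Moreover
$$\mathcal F(z)=\langle\psi,(H_0+s^{-1})\psi\rangle-2\langle\xi,\Gamma\psi\rangle+(\log\Omega'+\ell_n^\Omega+\log s)\|\xi\|^2 .$$

**Step 2: removing the fast pairs.** This step is an attractive analogue of Dyson's lemma [D]. Call particle $i$ *fast* if $e_i>\Lambda$, and in that case put $d_i=e_i-\Lambda/2\ge|k_i|^2/4$. Let $\mathcal N_{\rm f}$ count the fast particles (on $\mathfrak X_n$, the fast spectators).

Let $\Gamma_{\rm ff}$ be the part of $\Gamma$ in which both particles of the pair are fast. With all indices ranging over fast particles,
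$$\Gamma_{\rm ff}^*\xi=\frac1{\sqrt\pi}\sum_id_i\sum_{j\ne i}\frac{\xi_{ij}}{d_i+d_j}.$$
Therefore
$$2\langle\xi,\Gamma_{\rm ff}\psi\rangle\le\Big\langle\psi,\sum_id_i\,\psi\Big\rangle+\frac1\pi\int\sum_id_i\Big(\sum_{j\ne i}\frac{\xi_{ij}}{d_i+d_j}\Big)^2dk .$$

Expand the square. The diagonal terms add up to $\pi^{-1}\sum_{i<j}\int\xi_{ij}^2/(d_i+d_j)$. Since $d_i+d_j\ge\max(\Lambda,|q_{ij}|^2-\Lambda)$, this is at most $\log\Omega'\,\|\xi\|^2$.

For the other terms use
$$\frac{d_i}{(d_i+d_j)(d_i+d_l)}\le\frac4{|k_j|^2+|k_l|^2},\qquad 2\xi_{ij}\xi_{il}\le\frac{|k_l|}{|k_j|}\xi_{ij}^2+\frac{|k_j|}{|k_l|}\xi_{il}^2 .$$
Integrate the term containing $\xi_{ij}^2$ over $k_j$ at fixed $k_i+k_j$, using
$$\int\frac{|k_l|\,dk_j}{|k_j|(|k_j|^2+|k_l|^2)}=\pi^2 .$$
The total is at most $8\pi\langle\xi,\mathcal N_{\rm f}\xi\rangle$.

Let $\tilde\gamma$ be $\gamma$ without cutoff, restricted to pairs that are not both fast, and define $\tilde\Gamma$ accordingly. Then $\Gamma-\Gamma_{\rm ff}\le\tilde\Gamma$ as kernels, $\|\tilde\gamma\|^2\le4\Lambda$, and $\|\tilde\Gamma\|\le2n\sqrt\Lambda$. From (3.5) and (4.2) we obtain
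$$\Big\langle\psi,\Big(\sum_ih_i+\frac\Lambda4\mathcal N_{\rm f}+\frac1s\Big)\psi\Big\rangle-2\langle\xi,\tilde\Gamma\psi\rangle+\big\langle\xi,(c_*n-C\log n-8\pi\mathcal N_{\rm f})\xi\big\rangle\le\|\psi\|^2. \tag{4.3}$$

On the support of $\xi$ we have $\mathcal N_{\rm f}\le2\delta n$, so the last multiplier is at least $c_*n/2$. Hence $1/s\le Cn\Lambda$. This excludes $s=n^{-2}$, and so $\tau=\delta n$.

Now $\sum h_i\ge\mathcal M\ge\delta n/2$ on the support of $\psi$, so (4.3) gives $\|\psi\|\le C\sqrt\Lambda\|\xi\|$. By (4.2), $\mathcal F(z)\le\frac12\|\xi\|^2$. In the present units, (2.5) says $\|\xi\|^2\le2s^{-1}\|\psi\|^2+\mathcal F(z)$. Therefore
$$s\le C\Lambda. \tag{4.4}$$

Next complete the square in $\xi$ in (4.3). On the support of $\xi$, the inverse of the last multiplier is at most $(c_*n)^{-1}+Cn^{-2}(\log n+\mathcal N_{\rm f})$.

Splitting according to whether both energies are at most $1$ gives $\tilde\gamma^*\tilde\gamma\le C+C\Lambda(\nu_1+\nu_2)$. Consequently
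$$n^{-2}\langle\tilde\Gamma\psi,\mathcal N_{\rm f}\tilde\Gamma\psi\rangle\le C(1+\delta\Lambda)\langle\psi,\mathcal N_{\rm f}\psi\rangle .$$
The constants in these last three bounds do not depend on $\delta$. For small $\delta$ we conclude that
$$\Big\langle\psi,\Big(\sum_ih_i+\frac\Lambda8\mathcal N_{\rm f}\Big)\psi\Big\rangle-\frac{\|\tilde\Gamma\psi\|^2}{c_*(n-1)}\le C\Lambda\log n\,\|\psi\|^2. \tag{4.5}$$

**Step 3: few particles are fast or far away.** Apply Lemma 4.2 with
$$W=-c_*^{-1}\tilde\gamma^*\tilde\gamma+2\Lambda^2(\nu-\delta)\otimes(\nu-\delta)-2c_0U(x_1-x_2).$$
By Lemma 4.3, the infimum in Lemma 4.2 is at least $-1/n$. We check that $b\le C\Lambda^2$.

The second term of $W(u\otimes u)$ has rank one. The third has trace norm $O(1)$, by Fourier decomposition of $1-U$.

The first is a constant times the kernel of $\chi\varrho+(1-\chi)\varrho\chi$, where $\varrho$ is multiplication by
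$$u^2-u_{\rm f}^2=g_1g_2,\qquad g_1=\chi u,\quad g_2=u+u_{\rm f}.$$
Let $\chi'=\mathbf 1(e\le4\Lambda)$. Since $g_1$ is band-limited, the operator $\chi\varrho$ factors as $(\chi\circ g_1)(\chi'\circ g_2)$. Each factor has Hilbert–Schmidt norm at most $C\sqrt\Lambda$. The same argument applies to $\varrho\chi$.

On the support of $\psi$,
$$2\sum_{i<j}(\nu_i-\delta)(\nu_j-\delta)\le(\mathcal M-\delta n)^2\le C\Lambda^2n\log^2n .$$
Combining Lemma 4.2 with (4.5) therefore yields
$$\Big\langle\psi,\Big(\mathcal N_{\rm f}+\sum_{i\ge2}\mathbf 1(|x_i-x_1|>2\Lambda)\Big)\psi\Big\rangle\le\Lambda^5\|\psi\|^2. \tag{4.6}$$

**Step 4: a finite-dimensional average.** Let $D$ be the disc $\{|x|\le3\Lambda\}$, and let $V$ be the spectral subspace of $\chi\mathbf 1_D\chi$ for $[\frac12,1]$. Taking the trace gives $d:=\dim V\le C\Lambda^3$.

Each unit $v\in V$ equals $\chi\mathbf 1_Dv'$ for some $v'$ with $\|v'\|\le2$. Hence $\|\hat v\|_\infty\le C\Lambda$. The projection $P_V$ satisfies
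$$1-P_V\le2(1-\chi\mathbf 1_D\chi)\le6(1-\chi)+4\cdot\mathbf 1_{D^c}.$$

Let $\mathcal N_y'$ count those of the particles $2,\dots,n$ that lie outside the translated space $V_y$. By (4.6),
$$\int\big\langle\psi,\mathbf 1(|x_1-y|\le1)\,\mathcal N_y'\,\psi\big\rangle\,dy\le10\pi\Lambda^5\|\psi\|^2 .$$
The same integral without $\mathcal N'_y$ equals $\pi\|\psi\|^2$. Let $\mathcal N^V$ count all particles outside $V$. Markov's inequality gives
$$\int\|\mathbf 1(\mathcal N^V\le21\Lambda^5)\psi_y\|^2dy\ge\|\psi\|^2 .$$

The sector $\mathcal N^V=l$ is $\mathrm{Sym}^{n-l}V\otimes\mathrm{Sym}^lV^\perp$. By Schur's lemma, as in [CKMR], the average over unit $v\in V$ of the projection onto $v^{\otimes(n-l)}$ is the scalar
$$(\dim\mathrm{Sym}^{n-l}V)^{-1}\ge(n+1)^{-d}.$$
Since $21\Lambda^5\le A$, some unit $v\in V$ satisfies
$$\int\|\mathbf 1(\mathcal N^v\le A)\psi_y\|^2dy\ge(n+1)^{-d}\|\psi\|^2 .$$

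It remains to remove $f$. It is a sum of $2j+1$ tent functions, so
$$f(\mathcal M)=\int g(\omega)\,(e^{i\omega\nu})^{\otimes n}d\omega\qquad\text{with}\quad\|g\|_1\le C\log n .$$
By Minkowski's inequality there is an $\omega$ for which we may replace $\psi$ on the left by the unlocalised vector, and $v$ by $e^{-i\omega\nu}v$. This loses a factor $C\log^2n$ and does not change $|\hat v|$.

Return to the original units, where $\|f(\mathcal M)\psi^\circ\|^2\ge n^{-2}$. The integral in the proposition is at least $n^{-C\Lambda^3}\ge e^{-A}$. By (4.4), $\hat v$ is supported in $\{e\le C\Lambda^2\}\subset\{e\le A\}$. Finally $\|\hat v\|_\infty\le C\Lambda s^{-1/2}\le n^2$. ∎

## 5. Proof of Theorem 1

**Step 1: an almost optimal state with few excitations.** Take $v$ from Proposition 4.1. Use Section 3 with condensate $v$, and put
$$N=n,\qquad m=A^{10},\qquad w=m/(10A).$$
Let $\zeta^y=(\phi^y,\xi_y^\circ)$ be the coordinates of $z_y^\circ$. For $1\le j\le10A$ put
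$$p(j)=\int\mathcal D\big(\mathbf 1(\mathcal N\le jw)\zeta^y\big)\,dy .$$
We have $\mathcal D(\zeta)\ge\|\phi\|^2+\|\xi\|^2$, and $G\Gamma_+^*$ is a contraction that raises $\mathcal N$. So Proposition 4.1 gives $p(1)\ge\frac12e^{-A}$.

We claim that $p(j)\le n^C$. The projection $\Pi=\mathbf 1(\mathcal N\le m+3)$ is bounded by the number of particles (or spectators) in the state $v$. Also $\int|v_y\rangle\langle v_y|\,dy$ is the Fourier multiplier $4\pi^2|\hat v|^2$. Hence
$$\int\|\Pi z_y\|^2dy\le Cn^5\|z\|^2\qquad\text{for every } z. \tag{5.1}$$
By (2.6),
$$(\mathcal K+L)\phi^y=(L-1+\mathcal K-H_0)\psi_y^\circ+(\Gamma^*-\Gamma_+^*)\xi_y^\circ .$$
By (3.2), the operators on the right have norm at most $n^C$ and change $\mathcal N$ by at most one. Thus $\mathcal D(\mathbf 1(\mathcal N\le m)\zeta^y)\le n^C\|\Pi z_y^\circ\|^2$, and (5.1) proves the claim.

Since $2^{4A}e^{-A}$ exceeds every power of $n$, there is $j\le10A-2$ with $p(j+2)\le2p(j)$. Let $f=f(\mathcal N)$ equal $1$ up to $jw$, equal $0$ from $(j+1)w$ on, and be linear in between. The IMS identity is
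$$\mathcal F(f\zeta^y)=\operatorname{Re}\mathcal F(f^2\zeta^y,\zeta^y)-\tfrac12\sum_{i\ne l}\big(f(i)-f(l)\big)^2\,\mathcal F(\zeta_i^y,\zeta_l^y).$$
By (2.6) and (5.1), the first term on the right has integral $O(n^Ce^{-n})$ over $y$. By (3.6), the second has integral at most $Cw^{-2}m^{-1/2}p(j+2)$. Therefore
$$\int\mathcal F(f\zeta^y)\,dy\le Cw^{-2}m^{-1/2}\int\mathcal D(f\zeta^y)\,dy .$$

So some nonzero $\zeta'=f\zeta^y$ satisfies $\mathcal F(\zeta')\le Cw^{-2}m^{-1/2}\mathcal D(\zeta')$. By (3.7), $\mathcal D(\zeta')\le CA^2m^2\|\phi'\|^2$. Normalising $\|\phi'\|=1$, we obtain
$$\mathcal F(\zeta')\le CA^4m^{-1/2}=C/A,\qquad \|\eta'\|^2+n\mathcal E(v)\le CA^{22}. \tag{5.2}$$

Let $z'=(\psi',\xi')$ be the corresponding vector. It is supported in $\{\mathcal N^v\le A^{10}+2\}$, and $\|\psi'\|=1+o(1)$. By (2.5), $\|\xi'\|\asymp1$.

Since $\xi'=\sigma\otimes\phi'+o(1)$, it follows that $\|v\|_4\asymp1$. Then $\|\nabla v\|\asymp1$ by (5.2). By (2.7) there is a soliton $u$ with
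$$\|\nabla u\|\asymp1,\qquad n\|u-v\|^2\le CA^{22}.$$

**Step 2: changing the condensate to $u$.** We have $p_u^\perp\le2p_v^\perp+2\|u-v\|^2$, and hence
$$1+p_u^\perp\le(1+2\|u-v\|^2)(1+2p_v^\perp).$$
Tensor powers preserve inequalities between positive operators, so
$$2^{\mathcal N^u}\le e^{CA^{22}}\,3^{\mathcal N^v}.$$

From now on we use Section 3 with condensate $u$ and $m=A^{23}$. Let $\Pi'$ be the projection onto $\{\mathcal N^u\le m\}$ in $\mathfrak H_n$ and onto $\{\mathcal N^u\le m-2\}$ in $\mathfrak X_n$. The last inequality gives $\|(1-\Pi')z'\|\le e^{-cm}$.

The projection $\Pi'$ commutes with $\mathcal F_++\ell_n^\Omega\|\xi\|^2$, and the rest of $\mathcal F$ has norm at most $CnA$. Since $\mathcal F((1-\Pi')z')\ge0$,
$$\mathcal F(\Pi'z')\le\mathcal F(z')+CnAe^{-cm}\le C/A .$$

Let $\phi,\xi,\eta$ be the variables of $\Pi'z'$ relative to $u$. They are supported in $\{\mathcal N\le m\}$, and $\|\phi\|\asymp\|\xi\|\asymp1$. Now $\mathcal E(u)=0$ and $r=0$. So (3.4) and (3.7) give
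$$\mathcal B(\phi,\xi,\eta)+\beta_n^\Omega\|\xi\|^2\le\frac CA,\qquad \langle\phi,\mathcal K\phi\rangle+\|\eta\|^2+|\beta_n^\Omega|\le CA^2m^2. \tag{5.3}$$

**Step 3: changing the number of particles.** Let $N\in[n/2,2n]$. Keep $\phi$, and put
$$\tilde\eta=\sqrt2\,c_*^{-1}\mathsf M\phi,\qquad \tilde\xi=\sigma\otimes\phi+N^{-1/2}\tilde\eta,\qquad \Delta=\tilde\xi-\xi .$$
By (5.3), $\|\Delta\|\le CAm\,n^{-1/2}$. We compare $\mathcal B(\phi,\tilde\xi,\tilde\eta)$ with $\mathcal B(\phi,\xi,\eta)$ term by term.

- The part containing $\eta$ does not increase, because $\tilde\eta$ minimises it.
- The part linear in $\xi$ changes by at most $Cm^2\|\Delta\|$, by Lemma 3.1 and (5.3).
- For the part containing $S$, note that the kernel of $M$ is dominated by convolution with $|\hat u|$. So $M$ is bounded on $H^1$, uniformly in $\Omega$. Hence $\|(E')^{1/2}\tilde\xi\|\le CAm$, and Lemma 3.1 gives $\|S\tilde\xi\|\le Cm^2$. Since $S\ge-Cm^2$,
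$$\langle\tilde\xi,S\tilde\xi\rangle-\langle\xi,S\xi\rangle=2\operatorname{Re}\langle\Delta,S\tilde\xi\rangle-\langle\Delta,S\Delta\rangle\le Cm^2\|\Delta\| .$$

In addition, $\beta_n^\Omega\|\xi\|^2$ changes by at most $CA^2m^2\|\Delta\|$. The total increase is at most $CA^{72}n^{-1/2}\le C/A$.

Regard $(\phi,\tilde\xi)$ as the coordinates of an $N$-particle vector. By (3.4) and (5.3),
$$\mathcal F_N^{c_*N+\beta_n^\Omega}(\phi,\tilde\xi)\le C/A .$$
Since $\|\tilde\xi\|\asymp1$, inequality (2.4) gives $\beta_n^\Omega-\beta_N^\Omega\le C/A$.

Let $\Omega\to\infty$, and write $\beta_n=\ell_n-c_*n$. For all large $n$,
$$\beta_n-\beta_N\le Cn^{-1/300}\qquad(n/2\le N\le2n).$$
Exchanging the roles of $n$ and $N$ gives $|\beta_N-\beta_n|\le Cn^{-1/300}$ for $n\le N\le2n$. Summing over dyadic scales proves Theorem 1. ∎

## 6. The Stochastic Heat Flow

We use the following facts from [GQT, T].

- The law of the random measure $\mathcal Z_t$ is invariant under joint translations of its two variables, and its mean is the heat kernel $p_t$.
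- For $g_i,g_i'\in L^2$,
$$\mathbb E\prod_{i=1}^n\mathcal Z_t(g_i,g_i')=\Big\langle\bigotimes_ig_i,\;e^{-tH_n}\bigotimes_ig_i'\Big\rangle .$$
Here $H_n$ acts on all of $L^2(\mathbb R^{2n})$, and its restriction to symmetric functions is given by (2.3).
- $\mathcal Z_t$ is the limit in law, for the vague topology, of the fundamental solution of the critically tuned stochastic heat equation with spatially mollified noise.

Constants may now depend on $t$, $\theta$ and $\varphi$. For random variables, $\|\cdot\|_n$ is the $L^n(\mathbb P)$ norm.

### Proof of Theorem 2

Choose a lattice $\mathbb L$ so fine that $\sum_{y\in\mathbb L}\varphi_y\ge c>0$. Put $Y_y=\mathcal Z_t(\varphi,\varphi_y)$. By Cauchy–Schwarz for the positive operator $e^{-tH_n}$ and by translation invariance,
$$\mathbb EY_y^n\le\mathbb EY_0^n\le\|\varphi\|_{L^2}^{2n}e^{tB_n}. \tag{6.1}$$
Also $\mathbb EY_y\le Ce^{-c|y|^2}$. Hölder's inequality gives $\mathbb EY_y^n\le(\mathbb EY_y)^{1/n}(\mathbb EY_y^{n+1})^{1-1/n}$. By (6.1) and Theorem 1,
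$$\|Y_y\|_n\le\exp\big(e^{Cn}-c|y|^2/n^2\big).$$
Use this bound for $|y|>e^{C'n}$ and (6.1) for the other $y$. Since $\|Y_0\|_n\ge\mathbb EY_0>0$, Minkowski's inequality gives
$$c\|Y_0\|_n\le\|\mathcal Z_t(\varphi,1)\|_n\le e^{Cn}\|Y_0\|_n. \tag{6.2}$$
The upper bound in Theorem 2 follows.

For the lower bound, let $0<\epsilon<B_n$. Take a symmetric unit vector $\Psi$ in the spectral subspace of $H_n$ for $[-B_n,-B_n+\epsilon]$. Apply (2.3) with $\lambda=3B_n$. The operator acting on $\xi$ there is at least $\log3>1$, so
$$\langle\phi,(H_0+\lambda)\phi\rangle+\|\xi\|^2\le\lambda .$$
By (2.2), $\|H_0^{1/4}\Psi\|\le2n\lambda^{1/4}$. For $s=(4n)^{-4}\lambda^{-1}$ it follows that $\|\Psi-e^{-sH_0}\Psi\|\le\frac12$. Letting $\epsilon\to0$, we obtain
$$\|e^{-sH_0}e^{-tH_n}e^{-sH_0}\|\ge\tfrac14e^{tB_n}.$$

In position space this operator has the symmetric nonnegative kernel
$$\mathbb E\prod_i\mathcal Z_t\big(p_s(\cdot-x_i),\,p_s(\cdot-x_i')\big).$$
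By Hölder's inequality, the integral of this kernel over $x'$ is at most $\mathbb E\,\mathcal Z_t(p_s,1)^n$. Schur's test therefore gives
$$\mathbb E\,\mathcal Z_t(p_s,1)^n\ge\tfrac14e^{tB_n}.$$

Finally, $p_s\le Cs^{-1}\sum_{y\in\mathbb L}e^{-|y|^2/4}\varphi_y$, and $s^{-1}\le e^{Cn}$. So $\|\mathcal Z_t(p_s,1)\|_n\le e^{Cn}\|\mathcal Z_t(\varphi,1)\|_n$. Together with (6.2), this proves the lower bound. ∎

### Proof of Theorem 3

Write $\rho=\log z$.

*Upper bound.* Take $n=\lfloor c_*^{-1}\log\rho\rfloor$. By Theorem 2, $\log\mathbb EX^n=O(\rho)$. Markov's inequality gives
$$\log\mathbb P(X>z)\le-c_*^{-1}\rho\log\rho+O(\rho).$$

*Lower bound.* Fix an integer $m\ge4$. Put
$$s=\frac t{2m},\qquad Y=\mathcal Z_s(\varphi,\varphi),\qquad M_n=\mathbb EY^n,\qquad a=\frac{M_n}{4M_{n-1}},\qquad b=\frac{4M_{n+1}}{M_n}.$$
Both $\mathbb E[Y^n;Y\le a]$ and $\mathbb E[Y^n;Y>b]$ are at most $M_n/4$.

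For large $n$ there is $y_n\in[a,b]$ with
$$\mathbb P(Y>y_n)\ge y_n^{-n}. \tag{6.3}$$
Otherwise, integration by parts would give $M_n/2\le\mathbb E[Y^n;a<Y\le b]\le1+n\log(b/a)$, contradicting Theorem 2.

The same theorem shows that $C^{-1}sB_n\le\log y_n\le CsB_n$ for large $n$, with $C$ absolute. So for each large $z$ we can choose $n\sim c_*^{-1}\log\rho$ such that
$$2\rho/m\le\log y_n\le C_1\rho/m,$$
where $C_1$ is absolute. Put $k=\lfloor\rho/\log y_n\rfloor+2\le m$. Then
$$(1+2/m)\rho\le k\log y_n\le(1+2C_1/m)\rho. \tag{6.4}$$

Let $Y^{(1)},\dots,Y^{(k)}$ be independent copies of $Y$. We claim that for some $c_m>0$ independent of $z$,
$$\mathbb E(X-z)_+\ge\mathbb E\big(c_mY^{(1)}\cdots Y^{(k)}-z\big)_+. \tag{6.5}$$

First consider the mollified equation, and condition on the noise in the time intervals $[(2i-2)s,(2i-1)s]$ for $i\le k$. Taking the conditional expectation replaces the evolution in each gap by the heat kernel. Each gap has a length $s'\in[s,t]$, and $p_{s'}(x-x')\ge c\,\varphi(x)\varphi(x')$ with $c=c(m)>0$. So the conditional expectation of the mollified $X$ is at least $c_m$ times a product of $k$ independent mollified copies of $Y$. Jensen's inequality gives (6.5) for the mollified equation.

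The variables involved converge in law as the mollification is removed. For the test function $1$, this follows by truncation and the first moment formula. Their means do not depend on the mollification, and $(x-z)_+=x-\min(x,z)$. Hence (6.5) passes to the limit.

For large $z$, (6.4) gives $c_my_n^k\ge2z$. By (6.3), (6.5) and Hölder's inequality,
$$y_n^{-nk}\le\mathbb E(X-z)_+\le\|X\|_m\,\mathbb P(X>z)^{1-1/m}.$$
Using (6.4) again,
$$\liminf_{z\to\infty}\frac{\log\mathbb P(X>z)}{\rho\log\rho}\ge-\frac1{c_*}\cdot\frac{1+2C_1/m}{1-1/m}.$$
Letting $m\to\infty$ completes the proof. ∎
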